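# Generic three-parameter families of gradients need not be structurally stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thom asked whether generic $k$-parameter families of gradient vector fields are structurally stable, in particular for $k\le4$. The answer was known to be yes for $k\le2$ and no for $k\ge8$. We show that it is no for every $k\ge3$, on every closed manifold of dimension at least two. In dimension at least three it is no even if the potential is a fixed Morse function. The proof computes the obstruction section for gluing along a clean, non-transverse connecting orbit, and extracts topological moduli from its zero set.

## 1. Introduction

Let $M$ be a closed $n$-manifold and $D$ the closed unit ball in $\mathbb R^k$. Let $\mathcal G_k(M)$ be the space of smooth families $(f_\mu,g_\mu)_{\mu\in D}$ of functions and Riemannian metrics, with the $C^\infty$ topology. Write $X_\mu=\operatorname{grad}_{g_\mu}f_\mu$.

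A *weak equivalence* from $X$ to $X'$ is a map $H(x,\mu)=(h_\mu(x),\varphi(\mu))$, where $\varphi$ is a homeomorphism of $D$ and $h_\mu$ is a homeomorphism of $M$ taking oriented orbits of $X_\mu$ to those of $X'_{\varphi(\mu)}$. It is an *equivalence* if $H$ is continuous. A family is *structurally stable* if it is equivalent to all nearby families. This is the notion of stability in [PT] and [CP].

### Previous results

Thom's problem asks whether stable families are dense in $\mathcal G_k(M)$. The range $k\le4$ is the one relevant to catastrophe theory.

* Density holds for $k=0$ (Smale [S], Palis–Smale [PS]), for $k=1$ (Palis–Takens [PT]) and for $k=2$ (Dias Carneiro–Palis [CP]).
* Density fails in general for $k\ge8$ (Takens [T]).

To my knowledge the cases $3\le k\le7$ have remained open. Ilyashenko, Kudryashov and Schurov [IKS] found open sets of unstable three-parameter families of general vector fields on $S^2$. Their examples rely on polycycles, which gradients cannot have.

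### New results

Our results hold for a relation coarser than equivalence, modelled on the moderate equivalence of [IKS]. Call a zero a *saddle* if the flow near it is topologically that of a hyperbolic zero other than a sink or a source. Let $\operatorname{Sep}X\subset M\times D$ be the closure of the union of the unstable manifolds of all saddles of all $X_\mu$.

A *Sep-equivalence* is a weak equivalence whose restriction to $\operatorname{Sep}X$ is continuous. By compactness, it maps $\operatorname{Sep}X$ homeomorphically onto $\operatorname{Sep}X'$. Every equivalence is a Sep-equivalence.

Say that $X$ has **property $(M_d)$** if it has a smooth deformation $X^s$, with $s$ in a ball $S\subset\mathbb R^d$ about $0$ and $X^0=X$, such that:

* each Sep-equivalence class meets $S$ in a set of Hausdorff dimension at most $k-3$, and in a countable set if $k=3$;
* $X^s$ can be obtained by varying only $f$, and also by varying only $g$.

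If $d>k-3$, such a family is not structurally stable.

**Theorem A.** *Let $n\ge2$, $k\ge3$ and $d\ge1$. There is a nonempty open set $\mathcal U\subset\mathcal G_k(M)$ all of whose members have property $(M_d)$. Moreover, for every $(f,g)\in\mathcal G_k(M)$ there are $(\tilde f,g)\in\mathcal U$ with $\operatorname{grad}\tilde f$ arbitrarily $C^0$-close to $\operatorname{grad}f$.*

Together with [S, PS, PT, CP], this answers the density question for all $k$.

**Corollary.** *If $\dim M\ge2$, structurally stable families are dense in $\mathcal G_k(M)$ if and only if $k\le2$.*

The instability does not require degenerate critical points.

**Theorem B.** *Let $n\ge3$, $k\ge3$ and $d\ge1$. There are a Morse function $f$ on $M$ and a nonempty open set of families of metrics $(g_\mu)$ such that every family $\operatorname{grad}_{g_\mu}f$ has property $(M_d)$.*

Our moduli are invariants of families, not of individual vector fields. We make no claim about weak equivalence, or about the later version of moderate equivalence in [GI].

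### Method

We use the idea of Bao and Zhu [BZ], who build on the obstruction bundle gluing of Hutchings and Taubes [HT]. They keep a clean, non-transverse connecting orbit instead of perturbing it away. The broken trajectories that can be glued are then the zeros of an *obstruction section*, whose leading terms are explicit exponentials in the gluing parameters.

Bao and Zhu count these zeros to compute homology. We use their position. In Section 4 the leading part of the section is
$$\varepsilon+\kappa\,a\,e^{-T_-}-b\,e^{-T_+},$$
where $a$ and $b$ label the incoming and outgoing orbits. Three parameters control $\varepsilon,T_-,T_+$ independently, so every increasing affine relation $b=A+Ba$ is a limit of zero sets. An equivalence must respect all these relations, which forces it to preserve ratios of differences of the $a$'s. We derive the required gluing formulas directly, with parameters.

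Some other ingredients have precedents. The asymptotically affine passage through two saddle-nodes occurs in the "lips" of Kotova and Stanzo [KS]. Moduli caused by continuity in the parameter were found, for systems with recurrence, by Malta–Palis [MP] and Roussarie [R]. Lemma 3 is an elementary case of the topological rigidity of webs [DJ].

## 2. Three lemmas

We use the persistence theorem of Fenichel and Hirsch–Pugh–Shub [HPS, Theorem 4.1]: if a smooth flow has a compact, boundaryless, $r$-normally hyperbolic invariant manifold, then every $C^r$-close vector field has a $C^r$-close invariant manifold.

The next lemma is standard. We prove it because we need coordinates that are uniformly close to the identity. Parameters are treated as coordinates with zero velocity, and our coordinate changes preserve them. Fields are defined on a neighbourhood of the sets named.

**Lemma 1.** *Let $Y$ be a smooth field on a compact box $Q\subset\mathbb R^m$, and let $\Delta\subset\mathbb R^e$ be a closed ball about $0$. Fix $K$ sufficiently large, and let $Z$ be sufficiently $C^9$-close to $(Y(v),-Kz)$ on $Q\times\Delta$.*

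*(a) $Z$ is tangent to the graph of a $C^9$-small function $z=w(v)$. This graph contains every backward half-orbit that stays in $Q\times\Delta$.*

*(b) If $e=1$, a positive time change and a coordinate change $C^5$-close to the identity bring $Z$ to the form $(\tilde Y(v),-Kz)$, with $\tilde Y$ $C^5$-close to $Y$.*

*(c) Let $1<\beta_0<2$. A family of planar fields with parameter $\lambda$ that is $C^5$-close to $(-y_1,-\beta_0y_2)$ on a box about $0$ can be brought to the form $(-y_1,-\beta(\lambda)y_2)$. This uses a time rescaling depending only on $\lambda$ and a coordinate change $C^2$-close to the identity in $(y,\lambda)$.*

*Proof.* Cut off $Y$ and the perturbation outside a neighbourhood of $Q$, and regard $v$ as a point of a large torus. For large $K$ the torus $\{z=0\}$ is $9$-normally attracting, so it persists as a graph. After replacing $z$ by $z-w(v)$ we have $\dot z=-\Lambda(v,z)z$, with $\Lambda$ $C^7$-close to $K\cdot\mathrm{Id}$. Thus $|z|$ decays exponentially, which proves (a).

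For (b), multiply the field by $K/\Lambda$ to get
$$\dot v=\tilde Y(v)+zE(v,z),\qquad \dot z=-Kz,$$
with $E$ $C^6$-small. Let $\Phi_t$ be the flow of $\tilde Y$, and let $(v(t),e^{-Kt}z)$ be the solution starting at $(v,z)$. Put
$$\Pi(v,z)=\lim_{t\to\infty}\Phi_{-t}(v(t))=v+\int_0^\infty e^{-Kt}z\,D\Phi_{-t}(v(t))\,E(v(t),e^{-Kt}z)\,dt .$$
The relevant derivatives of $\Phi_{-t}$ and $v(t)$ grow at most exponentially, at a rate depending only on $Y$. For large $K$ the integral therefore converges in $C^5$ and is $C^5$-small. The coordinates $(\Pi,z)$ have the required property.

For (c), move the zero to the origin, diagonalize and rescale time. This gives $\dot y=L_\lambda y+E(y,\lambda)$, where $L_\lambda=-\operatorname{diag}(1,\beta(\lambda))$ and $E=\sum y_iy_jE_{ij}$ with $E_{ij}$ $C^2$-small. By the variational equations, the flow $\Phi_t$ and its $(y,\lambda)$-derivatives of order at most two are $O(e^{-(1-\theta)t})$, with $\theta$ as small as we like. Since $\beta_0<2$, the integral in
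$$\lim_{t\to\infty}e^{-tL_\lambda}\Phi_t(y)=y+\int_0^\infty e^{-tL_\lambda}E(\Phi_t(y),\lambda)\,dt$$
converges in $C^2$ and is $C^2$-small. This map linearizes the flow. ∎

**Lemma 2.** *(a) Let $o$ be a regular point of a function $V$ on the Euclidean plane. One can change $V$ in an arbitrarily small neighbourhood of $o$ so that $o$ becomes a hyperbolic saddle of $\nabla V$, with the old forward orbit $u$ of $o$ as an unstable separatrix.*

*(b) Near any later point of $u$ one can find a function $F$ with arbitrarily small support such that, for $\nabla(V+sF)$, the intersection of the separatrix with a later transversal moves with nonzero speed at $s=0$.*

*(c) Let $X=\operatorname{grad}_gf$. Suppose that $X'-X$ is supported in a compact set on which $df(X)>0$ and $df(X')>0$. Then $X'=\operatorname{grad}_{g'}f$ for a metric $g'$ that depends smoothly on $X'$ and equals $g$ wherever $X'=X$.*

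*Proof.* Use Fermi coordinates $(\sigma,\rho)$ along the orbit, with $o=(0,0)$. Then $V=V(\sigma,0)+O(\rho^2)$ and $\partial_\sigma V>0$.

For (a), add a compactly supported function equal to $\omega(\sigma)-L\theta(\sigma)\rho^2$ near $\rho=0$. Choose $\omega$ so that $V(\sigma,0)+\omega(\sigma)$ has a nondegenerate local minimum at $0$ and positive derivative for $\sigma>0$. Take $\theta(0)=1$ and $L$ large.

For (b), take $F=\theta(\sigma)\rho$ near $\rho=0$, with $\theta\ge0$ a bump function. The first variation of $\rho$ solves a scalar linear equation with forcing term $\theta$, so it is positive afterwards.

For (c), on the regular set of $f$ put
$$(g')^{-1}=g^{-1}-\frac{X\otimes X}{df(X)}+\frac{X'\otimes X'}{df(X')}.$$
This is positive definite and sends $df$ to $X'$. ∎

**Lemma 3.** *Let $\psi:(-1,1)\to\mathbb R$ be continuous and nonconstant, and let $t,t'\in(0,1)$. If*
$$\psi((1-t)x+ty)=(1-t')\psi(x)+t'\psi(y)\qquad\text{for all }x<y,$$
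*then $t=t'$.*

*Proof.* Fix $x_0$ and a smooth $\theta$ with compact support in $(x_0,1)$ and integral $1$. For $x<x_0$,
$$(1-t')\psi(x)=\frac1t\int\psi(w)\,\theta\Big(\frac{w-(1-t)x}{t}\Big)dw-t'\int\psi\theta .$$
Hence $\psi$ is smooth. Differentiating the functional equation in $y$ and letting $x\uparrow y$ gives $(t-t')\psi'(y)=0$ for all $y$. ∎

## 3. Reduction to a rigidity statement

This section contains what the two proofs have in common.

**Models.** We will construct a model family of gradients in $\mathbb R^m$, with $m=2$ for Theorem A and $m=3$ for Theorem B. It comes with functions $F_1,\dots,F_d$ supported away from its zeros. Its parameter ranges over a product $W=W_3\times N$ of small closed balls about $0$ in $\mathbb R^3$ and $\mathbb R^{k-3}$. The model does not depend on $\nu=(\mu_4,\dots,\mu_k)\in N$.

Let $Q\subset\mathbb R^m$ be a box containing the whole construction in its interior. Extend the model to $\mathbb R^n$ by using the product metric and adding $-K'|z|^2/2$ to the potential, where $z\in\mathbb R^{n-m}$ and $K'$ is large.

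Say that $(f,g)$ *contains the model* if, in some chart of $M$ and after rescaling $\mu$, the field $X$ and a constant multiple of $g$ are sufficiently $C^9$-close to those of the model near $Q\times\{|z|\le1\}\times W$. This is an open condition. For such a family put
$$X^s=\operatorname{grad}_g\Big(f+c\sum_j s_jF_j\Big),\qquad s\in S.$$
Here $S$ is a small closed ball, the constant $c>0$ compensates for the scaling of $g$, and the added term is cut off in $\mu$ just outside $W$. By Lemma 2(c), $X^s$ can also be obtained by varying only $g$. Write $\lambda=(\mu,s)$.

By Lemma 1(a) there is an invariant $m$-dimensional graph over $Q$ for each $\lambda\in W\times S$. On it the family is $C^9$-close, jointly in the point and $\lambda$, to the deformed model. All computations take place on this graph. Functions on it are extended to nearby points of $M$ by forgetting $z$.

**The moduli.** Each construction produces $C^1$ functions on $W\times S$, namely three *defining functions* and functions $a_0<\dots<a_{d+1}$. They are $C^1$-close to the corresponding functions of the model. In the model:

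* the defining functions vanish when $\mu_1=\mu_2=\mu_3=0$, and there they have invertible Jacobian in $(\mu_1,\mu_2,\mu_3)$;
* the variable $s_j$ changes only $a_j$, and it does so with nonzero derivative.

Consequently, for each $(\nu,s)$ the defining functions are coordinates on $W_3$ and have a unique common zero, which is close to $0$. Denote the corresponding parameter by $\lambda(\nu,s)$, and let $C$ be the set of these parameters. Put
$$t_j=\frac{a_j-a_0}{a_{d+1}-a_0}\quad(1\le j\le d),\qquad t=(t_1,\dots,t_d),\qquad \tau(\nu,s)=t(\lambda(\nu,s)).$$
Then $\tau$ is $C^1$, and $\tau(0,\cdot)$ is a $C^1$ embedding of $S$ in $\mathbb R^d$.

We will prove the following for some $\eta>0$ independent of $s$ and $s'$.

> **(R)** Let $H=(h,\varphi)$ be a Sep-equivalence from $X^s$ to $X^{s'}$ that moves every point of $\operatorname{Sep}X^s$ by less than $\eta$. Write $\lambda_*=\lambda(0,s)=(\mu_*,s)$ and $\lambda'_*=(\varphi(\mu_*),s')$. Then $\lambda_*'\in C$ and $t(\lambda'_*)=t(\lambda_*)$.

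Although (R) concerns only maps close to the identity, it controls all Sep-equivalences.

**Proposition 4.** *(R) implies $(M_d)$.*

*Proof.* Fix a family $Y$. Let $E$ be the set of $s$ for which there is a Sep-equivalence $H_s$ from $Y$ to $X^s$. The space of continuous maps $\operatorname{Sep}Y\to M\times D$ is separable. So $E$ is a countable union of sets $E_i$ such that $H_s$ and $H_{s'}$ are uniformly $\eta$-close on $\operatorname{Sep}Y$ whenever $s,s'\in E_i$.

Fix $s'\in E_i$. For every $s\in E_i$, statement (R) applies to $H_{s'}\circ H_s^{-1}$ and gives $\tau(0,s)\in\tau(N,s')$. The latter set has Hausdorff dimension at most $k-3$, and it is a point if $k=3$. Since $\tau(0,\cdot)$ is an embedding, the same holds for $E_i$. ∎

**Conventions for proving (R).** Call $(A,B)$ *admissible* if $B>0$ and all the numbers
$$b_j^*=A+Ba_j(\lambda_*),\qquad 0\le j\le d+1,$$
lie in $(-1,1)$. Then $(b_0^*,b_{d+1}^*)$ ranges over all increasing pairs in $(-1,1)$. By Lemma 3, the equality $t(\lambda_*')=t(\lambda_*)$ follows once we find a continuous nonconstant $\psi$ such that
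$$\psi(b_j^*)=(1-t_j(\lambda'_*))\,\psi(b_0^*)+t_j(\lambda_*')\,\psi(b_{d+1}^*)\tag{1}$$
for all admissible $(A,B)$ and $1\le j\le d$.

The orbit arcs to which we apply $H$ or $H^{-1}$ lie in the sets Sep. They run through a fixed finite chain of boxes: a neighbourhood of a saddle, flow boxes, and two boxes $\mathcal B_\pm$. They keep a fixed distance from the faces they do not cross. The image of such an arc follows it point by point within $\eta$, so it runs through the same boxes in the same order. We say that it *has the same route*. By Lemma 1(a), the image of such a backward half-orbit again lies in the invariant graph.

The model and the constants depending on it are fixed first. We then choose $W$ and $S$, then the required $C^9$-closeness, and finally $\eta$, each sufficiently small.

## 4. Proof of Theorem A

### The model

Choose a smooth function $G(x,\mu_1,\mu_2)$ that is positive for $|x|\le\frac14$ and satisfies
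$$G=(x+1)^2+\mu_1\quad(x\le-\tfrac14),\qquad G=(x-1)^2+\mu_2\quad(x\ge\tfrac14).$$
Take $K$ large enough for Lemma 1(b). Let $\ell(x)$ be nondecreasing, equal to $-K$ for $x\le-\frac14$ and to $K$ for $x\ge\frac14$. Let $\chi\ge0$ be a nonzero bump function supported in $(-\frac14,\frac14)$. On the Euclidean plane consider the potential
$$\int_0^xG\,dx+\tfrac12\ell(x)y^2+\mu_3\chi(x)y .$$

At $\mu=0$ its gradient has saddle-nodes $p=(-1,0)$ and $q=(1,0)$. They are joined by an orbit $\gamma$ on the $x$-axis. This connection is clean but not transverse, with a one-dimensional obstruction space.

Choose $0<a_0<\dots<a_{d+1}<1$, and let $u_j$ be the orbit through $(-\frac32,a_j)$ at $\mu=0$. It converges to $p$. By Lemma 2(a), insert a saddle $o_j$ at the point of $u_j$ where $x=-3$, adding a function independent of $\mu$. For $1\le j\le d$, choose $F_j$ as in Lemma 2(b), near the point of $u_j$ where $x=-2$. This is the model. Let $F$ denote its potential, extended to $\mathbb R^n$ as in Section 3.

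To place the model in a given family $(f,g)$, take a chart centred at a critical point of $f_0$, with $g_0$ Euclidean at the centre. Let $\theta$ be a cutoff function equal to $1$ near the domain of the model. For $v\in\mathbb R^n$ and small $\rho$, put
$$\tilde f_\mu(v)=f_\mu(v)+\theta(v/\rho,\mu/\rho)\big(f_\mu(0)-f_\mu(v)+\rho^2F(v/\rho,\mu/\rho)\big).$$
The gradient changes by $O(\rho)$. In the coordinates $(v/\rho,\mu/\rho)$, the new field on the domain of the model is the gradient of $F$ for the metrics $\rho^{-2}g$. These converge smoothly to the Euclidean metric. So $(\tilde f,g)$ contains the model when $\rho$ is small.

Let $\mathcal U$ be the set of families containing the model. It remains to prove (R) for each of them.

### The obstruction section

Apply Lemma 1(b) near the boxes $\mathcal B_\pm=\{|x\mp1|\le\frac23,\ |y|\le2\}$, reversing time for $\mathcal B_+$. In the new coordinates, still called $(x,y)$, the orbits in $\mathcal B_\pm$ are those of
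$$\dot x=G_\pm(x,\lambda),\qquad\dot y=\pm Ky,$$
where $G_\pm$ is $C^5$-close to $G$.

Let $a_j(\lambda)$ be the height at which the separatrix $u_j$ of $o_j$ crosses $\{x=-\frac32\}$. Let $P_\lambda$ be the transition map from $\{x=-\frac12\}$ to $\{x=\frac12\}$, defined for small $|y|$. The defining functions are
$$\delta_\pm(\lambda)=\min_xG_\pm(x,\lambda),\qquad\varepsilon(\lambda)=P_\lambda(0).$$
The minima are nondegenerate, so these functions are $C^1$ and are $C^1$-close to those of the model. In the model, $\delta_-=\mu_1$ and $\delta_+=\mu_2$. Also $\varepsilon=0$ when $\mu_3=0$, and $\partial\varepsilon/\partial\mu_3>0$ there because $\chi\ge0$. Thus the requirements of Section 3 are met.

An orbit can cross $\mathcal B_\pm$ only if $\delta_\pm>0$. In that case define the gluing parameters
$$T_\pm(\lambda)=K\int_{|x\mp1|\le1/2}\frac{dx}{G_\pm(x,\lambda)} .$$
Since $\partial_x^2G_\pm$ is close to $2$, there are constants $0<C_1<C_2$ with
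$$C_1\delta_\pm^{-1/2}\le T_\pm\le C_2\delta_\pm^{-1/2}.\tag{2}$$

An orbit entering at $(-\frac32,a)$ passes along $\gamma$ and leaves at $(\frac32,b)$ exactly when the obstruction section
$$\mathfrak s(a,b,\lambda)=P_\lambda(e^{-T_-}a)-e^{-T_+}b$$
vanishes. So $u_j$ reaches the *exit section* $\{x=\frac32\}$ at height
$$b_j(\lambda)=e^{T_+}P_\lambda\big(e^{-T_-}a_j(\lambda)\big),\tag{3}$$
provided that $|b_j(\lambda)|\le2$.

**Lemma 5.** *(i) For every admissible $(A,B)$ there are $\lambda_i=(\mu_i,s)\to\lambda_*$ with $\delta_\pm(\lambda_i)>0$ and $b_j(\lambda_i)\to b_j^*$ for all $j$.*

*(ii) If $\lambda_i'\to\lambda'$, $\delta_\pm(\lambda_i')>0$ and $\delta_-(\lambda')=0$, then*
$$\frac{b_j-b_0}{b_{d+1}-b_0}(\lambda_i')\longrightarrow t_j(\lambda').$$

Here and below, the subscript $i$ indexes a sequence of parameter values.

*Proof.* (i) Let $\kappa=P_{\lambda_*}'(0)>0$. Keep $\nu=0$ and $s$ fixed, and use the coordinates $(\delta_-,\delta_+,\varepsilon)$. For large $L$, set $\varepsilon=Ae^{-L}$ and consider the equations
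$$T_+-L=0,\qquad T_--L-\log(\kappa/B)=0$$
on the square $(C_1/2L)^2\le\delta_\pm\le(2C_2/L)^2$. By (2), each left side has opposite signs on the corresponding pair of opposite edges. The Poincaré–Miranda theorem gives a solution. These solutions tend to $\lambda_*$ as $L\to\infty$, and by (3),
$$b_j=e^{T_+}\varepsilon+e^{T_+-T_-}\big(\kappa a_j(\lambda_*)+o(1)\big)\longrightarrow A+Ba_j(\lambda_*).$$

(ii) By (2), $T_-\to\infty$. The mean value theorem gives
$$b_j-b_0=e^{T_+-T_-}\big(P'_{\lambda'}(0)+o(1)\big)(a_j-a_0),$$
and the claim follows on taking ratios. ∎

### Proof of (R)

For $|b|<1$, let $e(b)$ be the point of the exit section at height $b$, for the parameter $\lambda_*$. By Lemma 5(i), $(e(b),\mu_*)\in\operatorname{Sep}X^s$.

For a point $v$ near the exit section, let $\pi_\lambda(v)$ be the height at which its local orbit crosses that section. This is continuous in $(v,\lambda)$. Define
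$$\psi(b)=\pi_{\lambda_*'}\big(h_{\mu_*}(e(b))\big).$$
The function $\psi$ is continuous and uniformly close to the identity, so it is nonconstant.

Fix an admissible $(A,B)$ and take $\lambda_i$ from Lemma 5(i). Put $\lambda_i'=(\varphi(\mu_i),s')$, so that $\lambda_i'\to\lambda_*'$. Consider the arc of $u_j$ from $o_j$ to the exit section, for the parameter $\lambda_i$. Its image under $h_{\mu_i}$ has the same route. The image is therefore an arc of $u_j$ for $\lambda_i'$ that crosses $\mathcal B_-$ and ends near the exit section of $\mathcal B_+$. Hence $\delta_\pm(\lambda_i')>0$. Continuity of $H$ on $\operatorname{Sep}X^s$, applied to the endpoints, gives
$$b_j(\lambda_i')\longrightarrow\psi(b_j^*).\tag{4}$$

The two saddle-nodes at $\lambda_*$ lie in $\operatorname{Sep}X^s$, since one is the forward limit of $u_0$ and the other is the backward limit of $e(0)$. Their images are zeros in $\mathcal B_-$ and $\mathcal B_+$, so $\delta_\pm(\lambda_*')\le0$. As $\delta_\pm(\lambda_i')>0$, it follows that $\delta_\pm(\lambda_*')=0$.

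Thus $T_\pm(\lambda_i')\to\infty$, and (3) and (4) give $\varepsilon(\lambda_*')=0$. So $\lambda_*'\in C$. Finally, (4) and Lemma 5(ii) give (1). This proves (R), and with it Theorem A. ∎

## 5. Proof of Theorem B

### The model

Use coordinates $(x,y_1,y_2)$ on $\mathbb R^3$. Let $G(x)$ be positive on $(-1,1)$, equal to $1+x$ for $x\le-\frac14$ and to $1-x$ for $x\ge\frac14$. Let $\ell_1,\ell_2$ be nondecreasing functions of $x$ with
$$(\ell_1,\ell_2)=(-1,-\tfrac32)\quad(x\le-\tfrac14),\qquad(\ell_1,\ell_2)=(1,\tfrac74)\quad(x\ge\tfrac14).$$
For $K$ large, consider the potential
$$K\int_0^xG\,dx+\tfrac12\big(\ell_1y_1^2+\ell_2y_2^2\big).$$
Its Euclidean gradient has hyperbolic saddles $p=(-1,0,0)$ and $q=(1,0,0)$, joined by an orbit $\gamma$ on the $x$-axis. The curves $W^u(p)$ and $W^s(q)$ meet cleanly along $\gamma$, with a two-dimensional obstruction space.

Choose $0<c_0<\dots<c_d<1$. In the invariant plane $\{x=-1\}$, let $u_j$ be the orbit through $y=(1,c_j)$. Apply Lemma 2(a) in this plane to insert a saddle $o_j$ on $u_j$ at $y_1=5$. For $1\le j\le d$, apply Lemma 2(b) to choose $F_j$ at $y_1=4$. Multiply all the added functions by a cutoff in $x$ that is supported near $-1$ and equals $1$ on a smaller neighbourhood. Near $u_j$, the unstable manifold of $o_j$ is then the product of $u_j$ with an interval in $x$.

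Finally, add to the gradient the field
$$\chi\cdot\big(\mu_1\partial_{y_1}+(\mu_2+\mu_3y_1)\partial_{y_2}\big),$$
where $\chi\ge0$ is supported near the origin and $\chi(0)>0$. By Lemma 2(c), this amounts to changing only the metric. This is the model.

Place its extension to $\mathbb R^n$ in a chart of $M$, and extend the potential and the metrics. A $C^\infty$-small perturbation makes the potential a Morse function $f$. The families $(g_\mu)$ for which $(f,g)$ contains the model form a nonempty open set. We prove (R) for each of them.

### The obstruction section

Apply Lemma 1(b) and then Lemma 1(c) near the boxes $\mathcal B_\pm=\{|x\mp1|\le\frac23,\ |y_1|,|y_2|\le3\}$. The normal variable is $x\mp1$, and time is reversed where necessary. We obtain $C^2$ coordinates in which the orbits are those of
$$\begin{aligned}
\mathcal B_-:&\quad\dot x=K_-(x+1),&&\dot y_1=-y_1,&&\dot y_2=-\beta y_2,\\
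\mathcal B_+:&\quad\dot x=-K_+(x-1),&&\dot y_1=y_1,&&\dot y_2=\alpha y_2 .
\end{aligned}$$
The numbers $K_\pm,\beta,\alpha$ depend on $\lambda$ and are close to $K,\frac32,\frac74$. In particular $1<\beta<\alpha<2$.

Let $P_\lambda=(P^1,P^2)$ be the transition map from $\{x=-\frac12\}$ to $\{x=\frac12\}$. It is $C^2$ in $(y,\lambda)$. The defining functions are
$$\varepsilon_1=P^1(0),\qquad\varepsilon_2=P^2(0),\qquad\varepsilon_3=\partial_{y_1}P^2(0).$$
Put also $\kappa_1=\partial_{y_1}P^1(0)$ and $\kappa_2=\partial_{y_2}P^2(0)$. In the model at $\mu=0$, the variational equation along $\gamma$ is diagonal. It shows that $\kappa_1,\kappa_2>0$, and that the Jacobian of $(\varepsilon_1,\varepsilon_2,\varepsilon_3)$ in $(\mu_1,\mu_2,\mu_3)$ is triangular with positive diagonal.

The sheet of $W^u(o_j)$ along $u_j$ meets $\{y_1=1\}\subset\mathcal B_-$ in a $C^1$ curve $y_2=c_j(x,\lambda)$, for $x$ near $-1$. Write $c_j(\lambda)=c_j(-1,\lambda)$ and set
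$$a_j=-c_j(\lambda)^{-1/(\beta-1)}\quad(0\le j\le d),\qquad a_{d+1}=0.$$
The requirements of Section 3 are met.

Parametrize the half $x>-1$ of this curve by $x+1=\frac12\sigma^{K_-}$. Then $\sigma=e^{-T_-}$, where $T_-$ is the time needed to reach $\{x=-\frac12\}$. The orbit reaches the *exit section* $\{y_1=1\}\subset\mathcal B_+$ at $y_2=b$, a time $T_+$ after crossing $\{x=\frac12\}$, exactly when
$$\mathfrak s=P_\lambda\big(e^{-T_-},\,c_j(x,\lambda)e^{-\beta T_-}\big)-\big(e^{-T_+},\,be^{-\alpha T_+}\big)$$
vanishes.

Suppose $\varepsilon_1>0$. Eliminating $T_+$ and using Taylor's formula with $1<\beta<2$, we find $b=b_j(\sigma,\lambda)$, where
$$b_j(\sigma,\lambda)=\frac{\varepsilon_2+\varepsilon_3\sigma+\kappa_2c_j\sigma^\beta(1+\theta_2)}{\big(\varepsilon_1+\kappa_1\sigma(1+\theta_1)\big)^\alpha}.\tag{5}$$
Here $c_j=c_j(\lambda)$, and $\theta_1,\theta_2\to0$ as $\sigma\to0$, uniformly in $\lambda$.

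Let $c_*>0$ be a uniform lower bound for $\kappa_2c_j/\big(4(1+2\kappa_1)^2\big)$. Fix a small $\sigma_0>0$, depending only on the model, such that
$$|\theta_1|,|\theta_2|\le\tfrac12\quad\text{and}\quad c_*\sigma^{\beta-\alpha}>2\qquad\text{for }0<\sigma\le\sigma_0.\tag{6}$$
Define
$$b_j(\lambda)=\min_{0\le\sigma\le\sigma_0}b_j(\sigma,\lambda)\quad(j\le d),\qquad b_{d+1}(\lambda)=\varepsilon_2/\varepsilon_1^\alpha .$$
Thus $b_j$ is the lowest exit height of the $j$-th sheet, and $b_{d+1}=b_j(0,\lambda)$ is the exit height of the unstable separatrix of $p$.

**Lemma 6.** *Let $\lambda_i\to\bar\lambda$ with $0<\varepsilon_1(\lambda_i)\to0$. Suppose that*
$$A_i:=b_{d+1}(\lambda_i)\to A\in(-2,2),\qquad R_i:=-\big(\varepsilon_3\,\varepsilon_1^{\alpha/\beta-\alpha}\big)(\lambda_i)\to R\in[-\infty,\infty].$$
*Let $j\le d$.*

*(i) If $R<\infty$, the minimizing values of $\sigma$ tend to $0$, and $b_j(\lambda_i)\to A+Ba_j(\bar\lambda)$. Here, with $\beta$ and $\kappa_2$ evaluated at $\bar\lambda$,*
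$$B=(\beta-1)\,\kappa_2^{-1/(\beta-1)}\big(\max(R,0)/\beta\big)^{\beta/(\beta-1)}.$$

*(ii) If $R=\infty$, there are $\sigma_i\to0$ with $b_j(\sigma_i,\lambda_i)\to-\infty$.*

*Proof.* Substitute $\sigma=\varepsilon_1^{\alpha/\beta}r$ in (5):
$$b_j(\sigma,\lambda_i)=\frac{A_i-R_ir+\kappa_2c_jr^\beta(1+\theta_2)}{\big(1+\kappa_1(\sigma/\varepsilon_1)(1+\theta_1)\big)^\alpha}.$$
Since $\alpha>\beta$, for bounded $r$ the denominator tends to $1$ and $\theta_2$ tends to $0$, uniformly. Taking $r=1$ proves (ii).

Let $R<\infty$. For $r$ larger than a constant independent of $i$, the numerator is at least $\kappa_2c_jr^\beta/4$. The denominator is at most $(1+2\kappa_1)^2\max(1,\sigma/\varepsilon_1)^\alpha$. As $r^\beta\varepsilon_1^\alpha=\sigma^\beta$, for these $r$ we get
$$b_j(\sigma,\lambda_i)\ge c_*\min(r^\beta,\sigma^{\beta-\alpha}).$$
By (6), this exceeds $2$ when $r$ is large, whereas the value at $r=0$ is $A_i<2$. So the minimum is attained in a fixed bounded range of $r$.

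If $R$ is finite, the minimum therefore tends to
$$\min_{r\ge0}\big(A-Rr+\kappa_2c_jr^\beta\big)=A+Ba_j(\bar\lambda).$$
If $R=-\infty$, the numerator is eventually at least $A_i$, so the minimum tends to $A$. ∎

### Proof of (R)

On $\mathcal B_+\cap\{y_1>0\}$ the function $\pi_\lambda=y_2/y_1^\alpha$ is a first integral. Let $e(b)$ and $e'(b)$ be the points with coordinates $(1,1,b)$ for $\lambda_*$ and $\lambda_*'$ respectively. They lie on the unstable manifold of $q$. For $|b|<1$ put
$$\psi(b)=\pi_{\lambda_*'}\big(h_{\mu_*}(e(b))\big).$$
The backward orbit of $h_{\mu_*}(e(b))$ stays in $\mathcal B_+$. So this point lies in the local unstable manifold of $q$, on the orbit of $e'(\psi(b))$. Hence $\psi$ is injective. It is also continuous and close to the identity, so it is strictly increasing.

For $j\le d$, a *$j$-arc* is a backward half-orbit of the kind described by (5). It comes from $o_j$ along $u_j$, has $0<\sigma\le\sigma_0$, follows $\gamma$, and ends near the exit section. Its *height* is the value of $\pi_\lambda$ at its endpoint, namely $b_j(\sigma,\lambda)$.

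Consider a sequence of $j$-arcs with $\sigma\to0$ and heights in $[-\frac32,\frac32]$. Their images under $H$ or $H^{-1}$ are eventually $j$-arcs. Indeed, the images have the same route. They also cross $\{y_1=1\}\subset\mathcal B_-$ at $|x+1|<\frac12\sigma_0^{K_-}$, because $\eta$ and the closeness to the model were chosen after $\sigma_0$.

Fix an admissible $(A,B)$, and let $R>0$ correspond to $B$ in Lemma 6 at $\lambda_*$. Keep $\nu=0$ and $s$ fixed. For each small $\varepsilon_1>0$, Brouwer's theorem gives a solution $(\varepsilon_2,\varepsilon_3)$ of
$$\varepsilon_2=A\,\varepsilon_1^{\alpha(\lambda)},\qquad\varepsilon_3=-R\,\varepsilon_1^{\alpha(\lambda)-\alpha(\lambda)/\beta(\lambda)},$$
where $\lambda$ has coordinates $(\varepsilon_1,\varepsilon_2,\varepsilon_3)$. By Lemma 6 we obtain $\lambda_i=(\mu_i,s)\to\lambda_*$ with $b_j(\lambda_i)\to b_j^*$ for all $j$. Put $\lambda_i'=(\varphi(\mu_i),s')$.

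The image of the connection $\gamma$ at $\lambda_*$ is a connection with the same route, so
$$\varepsilon_1(\lambda_*')=\varepsilon_2(\lambda_*')=0.$$
For $\lambda_i$, the unstable separatrix of $p$ reaches the exit section at points tending to $e(A)$. Its image has the same route. Hence $\varepsilon_1(\lambda_i')>0$ and $b_{d+1}(\lambda_i')\to\psi(A)$.

Pass to a subsequence so that Lemma 6 applies to $\lambda_i'$, with some limit $R'\in[-\infty,\infty]$. Then $b_j(\lambda_i')$ has a limit $b_j'\in[-\infty,\infty)$. We claim that
$$b_j'=\psi(b_j^*)\qquad(j\le d).\tag{7}$$

The minimizing $j$-arcs for $\lambda_i$ have $\sigma\to0$, and $\sigma>0$ because $b_j^*<A$. Their exit points tend to $e(b_j^*)$. Their images are therefore $j$-arcs with heights tending to $\psi(b_j^*)$. This gives $b_j'\le\psi(b_j^*)$.

Suppose the inequality is strict. Choose $b\in(-1,b_j^*)$ with $b_j'<\psi(b)$. By Lemma 6 there are $\sigma_i\to0$ with $b_j(\sigma_i,\lambda_i')<\psi(b)$. On the other hand,
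$$b_j(0,\lambda_i')\to\psi(A)>\psi(b).$$
The intermediate value theorem gives $j$-arcs for $\lambda_i'$ with $\sigma\to0$ and height exactly $\psi(b)$. Their exit points tend to $e'(\psi(b))$. Applying $H^{-1}$ gives $j$-arcs for $\lambda_i$ with heights tending to $b<b_j^*$. This contradicts $b_j(\lambda_i)\to b_j^*$ and proves (7).

By (7), we have $-\infty<b_j'<\psi(A)$, so Lemma 6 forces $0<R'<\infty$. It follows that $\varepsilon_3(\lambda_i')\to0$, and so $\lambda_*'\in C$. Lemma 6 and (7) also give a number $B'>0$ with
$$\psi(b_j^*)=\psi(A)+B'a_j(\lambda_*')\qquad(0\le j\le d+1).$$
This implies (1). Thus (R) holds, and Theorem B follows from Proposition 4. ∎
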